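\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\title[Sorting with stacks in series]{Sorting with $\log_2 n-\Theta(\log\log n)$ stacks in series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Knuth asked how many stacks in series are needed to sort every permutation of length $n$. We show that the answer is $\log_2n-\Theta(\log\log n)$. In particular, merge sorting is not optimal to within an additive constant: $k$ stacks sort every permutation of length $\Omega(k2^k/\log k)$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Definitions and Knuth's Question}
A \emph{list} is a sequence of distinct integers, and a \emph{factor} of a list is a string of consecutive entries. In a \emph{pass}, the entries of a list are pushed onto a stack from left to right, and are popped, at moments of our choice, to form a new list. Using $k$ stacks in series is the same as making $k$ passes, since the operations of the passes can be interleaved.

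Let $S_k(n)$ be the number of permutations of length $n$ that $k$ passes can sort. By relabeling, this is also the number of lists that $k$ passes can make of $12\cdots n$. Let $f(n)$ be the least $k$ for which $S_k(n)=n!$. Passes can act side by side on consecutive factors, so $S_k(n+n')\geq S_k(n)S_k(n')$, and
\[\mu_k=\lim_{n\to\infty}S_k(n)^{1/n}=\sup_n S_k(n)^{1/n}.\]
All logarithms in this paper are to base 2.

Knuth \cite[Section 5.2.4, Exercises 19 and 20]{knuth} observed that $\mu_k\leq 4^k$, deduced that
\[\tfrac12\log n-O(1)\leq f(n)\leq\lceil\log n\rceil,\]
and asked for the true rate of growth of $f(n)$. The question is listed as open in Vatter's recent survey \cite{vatter}. The bound $\mu_2\leq13.374$ of Albert, Atkinson and Linton \cite{aal} raises the constant $\frac12$ to $0.534$, and Schaeffer \cite{schaeffer} raised it to $0.561$. As far as we know, the upper bound has only been lowered by an additive constant, using the fact that two stacks sort all permutations of length six \cite{tarjan}.

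We improve both bounds, far enough to find the order of the second term. We prove that for absolute constants $c,C>0$ and all large $k$ and $n$,
\[c\,\frac{k}{\log k}\,2^k\leq\mu_k\leq k^C2^k\]
and
\[\log n-O(\log\log n)\leq f(n)\leq\log n-\log\log n+\log\log\log n+O(1).\]

The idea has a parallel in the study of 1324-avoiding permutations. Following Claesson, Jel\'{\i}nek and Steingr\'{\i}msson \cite{cjs}, one colors the entries of such a permutation, and encodes it by two words that list the colors by position and by value. B\'ona \cite{bona} obtained a better bound by showing that the two words are not independent. The estimate $\mu_k\leq4^k$ has a similar weakness. Roughly speaking, it allows each pass one binary word on its input, telling which entries are held back, and another on its output, telling where they reappear. In Sections 3--5 we show that the two words are so dependent that an entry carries one bit per pass, with only $O(\log k)$ further bits in total. Section 2, which can be read on its own, shows that these further bits exist. It gives a sorting method in which each entry uses both words during about $\log k$ passes.

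Two devices are borrowed. Ignoring the order inside blocks until the end of the count goes back to Aggarwal and Vitter \cite{av}. Separating short from long stays on a stack is in the spirit of Paul, Pippenger, Szemer\'edi and Trotter \cite{ppst}.

\section{Splitting and merging at the same time}
\subsection{The basic move}
For a list $U$, let $U^+=U$, and let $U^-$ be the reverse of $U$. A \emph{shuffle} of disjoint lists is a list of all their entries that contains each of them as a subsequence.

\begin{proposition}\label{move}
Let $U'$ and $U''$ be complementary subsequences of $U$, and let $H$ be any shuffle of $(U'')^-$ and $V$. Then one pass can turn $UV$ into $U'H$.
\end{proposition}

\begin{proof}
While reading $U$, pop the entries of $U'$ at once, and keep those of $U''$. Then produce $H$, at each step either popping an entry of $U''$ or letting the next entry of $V$ through.
\end{proof}

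If $V$ is empty, this move is a split, and if $U'$ is empty, it is a merge. Let $n_k$ be the largest $n$ with $f(n)\leq k$. Arranging one half of a list in decreasing order and the other in increasing order, and then merging, gives Knuth's inequality
\begin{equation}\label{double} n_{k+1}\geq2n_k.\end{equation}
We will do better by letting a tree of splits and a tree of merges share one branch.

\begin{lemma}\label{round}
Let $d\geq1$ and $D=2^d$. There are signs $\epsilon_1,\dots,\epsilon_D$ and $\delta_1,\dots,\delta_{D-1}$ with the following property. Let a list $U$ be partitioned into subsequences $U_1,\dots,U_D$, and let $H$ be any shuffle of $U_D^{\epsilon_D},V_1^{\delta_1},\dots,V_{D-1}^{\delta_{D-1}}$. Then $d$ passes can turn
\[UV_1\cdots V_{D-1}\qquad\text{into}\qquad U_1^{\epsilon_1}\cdots U_{D-1}^{\epsilon_{D-1}}H.\]
\end{lemma}

\begin{proof}
The case $d=1$ is Proposition \ref{move}. Let $d\geq2$, let $D'=D/2$, and let $\epsilon'_h,\delta'_h$ be the signs for $d-1$. Let $U'_h$ be the subsequence of $U$ formed by $U_{2h-1}$ and $U_{2h}$. In $d-1$ passes, turn $UV_1\cdots V_{D'-1}$ into
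\[(U'_1)^{\epsilon'_1}\cdots(U'_{D'-1})^{\epsilon'_{D'-1}}H_1.\]
In the same passes, turn $V_{D'}\cdots V_{D-1}$ into a shuffle $H_2$, with $V_{D'}$ in the role of $U$ and all its entries in the last subsequence. In the last pass, split each $U'_h$ with $h<D'$ into its two parts. Also apply Proposition \ref{move} to $H_1H_2$, letting the entries of $U_{D-1}$ go ahead. The resulting signs are $\epsilon_{2h-1}=\epsilon'_h$ and $\epsilon_{2h}=-\epsilon'_h$, together with $\delta_{D'}=\epsilon'_{D'}$ and, for $h<D'$, $\delta_h=-\delta'_h$ and $\delta_{D'+h}=\delta'_h$.

To obtain a prescribed $H$, let $H_2$ be its restriction to the entries of $V_{D'},\dots,V_{D-1}$. To get $H_1$, reverse the rest of $H$, and insert the entries of $U_{D-1}$ so that $(U'_{D'})^{\epsilon'_{D'}}$ is a subsequence.
\end{proof}

\subsection{Sorting in rounds}

\begin{theorem}\label{construction}
For all positive integers $d$ and $r$, every permutation of length $r^2(2^d-1)^{4r-2}$ can be sorted by $1+(4r-1)d$ passes.
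\end{theorem}

\begin{proof}
Let $E=2^d-1$ and $t=4r-1$. A first pass, to be chosen last, produces a list $U(0)$. Let $V(0)$ be empty. Then come $t$ rounds of $d$ passes each. Round $i$ applies Lemma \ref{round} with $U=U(i-1)$ and $V_1\cdots V_E=V(i-1)$. We write its result as $U(i)V(i)$, where $V(i)=H$, and we write $T(i)$ for its list $U_D^{\epsilon_D}$.

First we describe where entries can be sent. Regard $U(0)$ as a single \emph{compartment}. In each round, every compartment of $U(i-1)$ leaves one compartment, possibly empty, in each of $U_1,\dots,U_D$. So $U(i)$ is a concatenation of $E^i$ compartments, and $T(i)$ is a concatenation of $E^{i-1}$. Each compartment is a subsequence of $U(0)$ or the reverse of one, and its place determines which. The partitions in Lemma \ref{round} are arbitrary. We may therefore prescribe for every entry a compartment of one of $T(1),\dots,T(t)$ in which it will appear. Then $U(t)$ is empty.

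Next we describe what can be merged. A \emph{shape} is a sequence of directions, up or down. A list has that shape if it is a concatenation of monotone runs, possibly empty, with those directions. Reversing the list reverses the sequence and flips each direction. Let $\sigma_t$ consist of one up. Let $\sigma_{i-1}$ be the concatenation of $E$ copies of $\sigma_i$, with the $h$th copy reversed in this sense if $\delta_h=-$. So $\sigma_i$ has $q_i=E^{t-i}$ runs.

If $V(i-1)$ has shape $\sigma_{i-1}$, we can cut it so that each $V_h^{\delta_h}$ has shape $\sigma_i$. If $T(i)$ also has shape $\sigma_i$, then merging corresponding runs gives a list $V(i)$ of shape $\sigma_i$. Hence the permutation is sorted if every $T(i)$ has shape $\sigma_i$.

Leave $T(i)$ empty for $i<2r$. For $2r\leq i\leq t$, the list $T(i)$ has $g_i=E^{2i-4r}$ compartments for each of its $q_i$ runs. Cut the set of values into $g_i$ equal intervals, called the \emph{strips} of round $i$. We treat the rounds in the order $i=t,t-1,\dots,2r$. For round $i$, we remove from each strip, $q_i$ times in succession, a longest monotone subsequence of its remaining entries.

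By the Erd\H{o}s--Szekeres theorem \cite{es}, a list of length $h$ has a monotone subsequence of length at least $\sqrt h$. As $h-\sqrt h\leq(\sqrt h-\frac12)^2$, each removal from a nonempty strip lowers the square root of its size by at least $\frac12$. Suppose that each strip of round $i$ starts with at most $(xq_i)^2$ entries, where $x\geq\frac12$. Then it ends with at most $((x-\frac12)q_i)^2$. A strip of round $i-1$ consists of $E^2$ of these, so it starts with at most $((x-\frac12)q_{i-1})^2$ entries. For $i=t$ we can take $x=r$. So no entries remain after the $2r$ rounds.

Now give each run of $T(i)$ one of the removed subsequences from each strip of round $i$. Put them in its $g_i$ compartments, with the strips ordered in the direction of the run. It remains to make each subsequence itself point in that direction. This prescribes whether it must be increasing or decreasing in $U(0)$. The first pass achieves this by a split that reverses exactly the subsequences that point the wrong way.
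\end{proof}

\begin{corollary}\label{upper}
We have $n_k=\Omega(k2^k/\log k)$. Consequently, $\mu_k=\Omega(k2^k/\log k)$ and
\[f(n)\leq\log n-\log\log n+\log\log\log n+O(1).\]
\end{corollary}

\begin{proof}
For large $k$, let $d=\lceil\log(k/\log k)\rceil$ and $r=\lfloor k/(4d)\rfloor$. Apply Theorem \ref{construction}, and use (\ref{double}) for the unused passes. This gives
\[n_k\geq r^2\,2^{k-1-d}\,(1-2^{-d})^{4r-2}.\]
Both $r$ and $2^d$ are of order $k/\log k$, so the last factor is bounded below, and the bound on $n_k$ follows. Finally, $\mu_k\geq(n_k!)^{1/n_k}\geq n_k/e$.
\end{proof}

\section{Words over a three-letter alphabet}
\subsection{Coloring a pass}
We turn to the upper bound for $\mu_k$. A \emph{history} is a sequence of lists $p^0=12\cdots n,\,p^1,\,p^2,\dots$, together with passes that turn each into the next. Pass $j$ turns $p^{j-1}$ into $p^j$. Restricting a history to a set of entries gives a history of that set.

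Fix pass $j$. Let $I(x)$ consist of $x$ and the entries pushed while $x$ is on the stack, and call $|I(x)|$ the \emph{size} of $x$ in this pass. Each $I(x)$ fills a factor of both $p^{j-1}$ and $p^j$. Any two of these sets are nested or disjoint, and disjoint ones come in the same order in both lists. Given a \emph{threshold} $c$, color the entries as follows.
\begin{enumerate}
\item Color $x$ by $L$ if its size is more than $c$.
\item Otherwise, color $x$ by $B$ if the first operation on an $L$-entry after $x$ is popped exists and is a pop.
\item Color all other entries by $A$.
\end{enumerate}

\begin{example}
In the pass that turns $123456$ into $245361$, the entry $1$ has size $6$, the entry $3$ has size $3$, and the others have size $1$. For $c=2$, the colors spell $LALBBB$ on the input and $ABBLBL$ on the output.
\end{example}

\begin{proposition}\label{colors}
\begin{enumerate}
\item[(a)] If the $B$-entries are erased from $p^j$, the $L$-entries form at most $n/c$ factors.
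\item[(b)] If the $A$-entries are erased from $p^{j-1}$, the $L$-entries form at most $n/c$ factors.
\item[(c)] The $L$-entries can be partitioned into at most $2n/c$ \emph{chains}. Each chain is consecutive among the $L$-entries in both lists, and is reversed by the pass.
\end{enumerate}
\end{proposition}

\begin{proof}
The operations on $L$-entries form alternating strings of pushes and of pops. The last entries of the strings of pushes have disjoint sets $I(x)$, so there are at most $n/c$ strings of each kind. No operation on an $L$-entry occurs while an entry of another color is on the stack. Such an entry is a $B$ if it is popped between two pops of one string, and an $A$ if it is pushed between two pushes of one string. This proves (a) and (b).

For (c), ignore the other colors. Let $y$ follow $x$ in $p^{j-1}$. Put them in the same chain if $y$ is pushed right after $x$, and $x$ is popped right after $y$. If this fails, then $x$ ends a string of pushes other than the last, or $y$ ends a string of pops.
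\end{proof}

Reversing all lists and the order of the passes gives a history with the same sizes, and exchanges (a) and (b). We use no other property of $A$ and $B$. So each statement below has a \emph{mirror image}, in which time runs backward and $A$ and $B$ are exchanged.

\subsection{Tilings}
A \emph{tiling} of a set $Y$ at time $j$ is a partition of $Y$ into nonempty factors of the restriction of $p^j$ to $Y$. The next lemma pulls a tiling back through one pass.

\begin{lemma}\label{tiling}
Let $Y$ have a tiling with $t$ parts at time $j$. In each of the following, sizes refer to pass $j$, and each new part lies in an old one.
\begin{enumerate}
\item[(S)] If all entries of $Y$ have size at most $a$, then after deleting at most $ta$ entries, $Y$ has a tiling at time $j-1$ with at most $t$ parts.
\item[(L)] If all entries of $Y$ have size more than $c$, then $Y$ has a tiling at time $j-1$ with at most $t+2n/c$ parts.
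\item[(M)] In any case, $Y$ can be split into two sets that have tilings at time $j-1$ with at most $3t$ parts in total.
\end{enumerate}
\end{lemma}

\begin{proof}
For (S), call the maximal sets $I(x)$ of size at most $a$ \emph{packets}. They are disjoint and cover $Y$. A packet that meets two parts contains two entries of different parts that are adjacent in the restriction of $p^j$ to $Y$. So there are fewer than $t$ such packets, and we delete their entries. Remaining entries of different parts lie in different packets, so the pass does not change their order.

For (L), intersect the parts with the chains. The common refinement of two tilings has at most as many parts as the two together, and each new part is a factor of a chain.

For (M), let $Y'$ be the set of entries that are pushed after all entries of earlier parts have been popped, and let $Y''$ be the rest of $Y$. The parts cut $Y'$ into at most $t$ factors at time $j-1$. The entries of $Y''$ in any one part are all on the stack at the same moment. Hence no entry of a later part lies between two of them in $p^{j-1}$. Label the entries of $Y''$ by their parts, and read the labels in the order of $p^{j-1}$. The resulting word has no subsequence $\alpha\beta\alpha\beta$ with $\alpha\neq\beta$. Such a word on $t$ letters consists of at most $2t-1$ constant factors \cite{ds}, and these tile $Y''$.
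\end{proof}

\section{A connection between the two words of a leg}
\subsection{Legs and records}
From now on $k$ is large. We make no attempt to economize on constants, and set
\[\gamma=10^{-4},\qquad W=10^6,\qquad g=k^{20},\qquad m=\lceil(8/\gamma)\log g\rceil.\]
Then $m=O(\log k)$, $g\leq2^{\gamma m/8}$, and $g^{W-2}\geq2^{11m}$. Adding passes that change nothing, we assume that the history has $K=Tm$ passes, where $T=\lceil k/m\rceil$. We group them into $T$ consecutive \emph{legs} of $m$ passes. Since we only need to bound $\mu_k$, we assume that $g^k$ divides $n$. For $s\leq k$, the \emph{blocks of level $s$} of a list are obtained by cutting it into factors of length $g^s$. They are identified by their numbers from left to right.

Each entry $x$ gives each leg a direction. The \emph{pivot} is the largest $r\in\{0,\dots,k\}$ such that the size of $x$ exceeds $g^r$ in at least $0.49m$ passes of the leg. Color these $m$ passes with threshold $g^r$. If $x$ is colored $B$ more often than $A$, we say that $x$ is \emph{backward} in this leg. Otherwise, or if there is no pivot, $x$ is \emph{forward}.

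For the rest of this section, fix a leg, from $p^i$ to $p^{i+m}$, and a level $s$ with $W+2\leq s\leq k-W$. The \emph{start blocks} are the blocks of level $s$ of $p^i$. The \emph{end blocks} are the blocks of level $s-2$ of $p^{i+m}$. There are $N=n/g^{s-2}$ end blocks and $N/g^2$ start blocks. Put $a=g^{s-W}$ and $c=g^{s+W}$, so that
\begin{equation}\label{small}
n/c\leq2^{-11m}N,\qquad aN\leq2^{-11m}n,\qquad N\leq2^{-11m}n.
\end{equation}
The \emph{record} of an entry is the word $F\in\{S,M,L\}^m$ that tells, for each pass of the leg, whether its size is at most $a$, in $(a,c]$, or more than $c$. Let $\ell(F)$ and $\rho(F)$ be the numbers of letters $L$ and $M$ in $F$.

Listing the records in the order of $p^i$ and in the order of $p^{i+m}$ gives the two words of the leg. We will show that, for forward entries, the second word has few different letters in a typical end block. We then deduce that the first word nearly determines the end block of each entry.

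\subsection{The connection}

\begin{lemma}\label{few}
One can delete at most $2^{-2m}n$ forward entries so that the following holds. Let $N_F$ be the number of end blocks that contain a remaining forward entry with record $F$. Then for every set $\mathcal M$ of $\rho$ passes of the leg,
\[\sum_F N_F\leq3^\rho\,2^{(1-\gamma)m}N,\]
where the sum is over the records whose letters $M$ are exactly at $\mathcal M$.
\end{lemma}

\begin{proof}
By Hoeffding's inequality, at most $2e^{-0.0002m}2^m$ of these records have $|\ell(F)-m/2|>0.01m$. For them we use $N_F\leq N$.

Consider a forward entry $x$ whose record has $0.49m\leq\ell(F)\leq0.51m$. It has a pivot $r\geq s+W$. In this proof, colors refer to the threshold $g^r\geq c$. Let $\mathcal B$ be the set of passes in which $x$ is colored $B$, and let $\mathcal E$ be the set of passes in which its size is in $(c,g^r]$. As $x$ is colored $L$ at least $0.49m$ times and is forward,
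\[|\mathcal B|\leq0.255m\qquad\text{and}\qquad|\mathcal E|\leq0.02m.\]
The binary entropies of $0.255$ and $0.02$ are less than $0.82$ and $0.15$. So there are at most $(k+1)2^{0.97m}$ choices for $(r,\mathcal B,\mathcal E)$.

Fix one choice, along with $\mathcal M$, and tile the corresponding entries at time $i+m$ by the end blocks. Pull this tiling back through the leg by Lemma \ref{tiling}, treating each set that arises separately. At a pass in $\mathcal M$ use (M), at a pass in $\mathcal E$ use (L), and at any other pass in $\mathcal B$ use (S).

At each remaining pass, every entry is either colored $L$, or colored $A$ with size at most $a$. By Proposition \ref{colors}(a), at most $2n/c$ further cuts in a tiling make every part one-colored. We then split the set by color, and use (L) on one half and (S) on the other.

There are never more than $2^m$ sets. So by (\ref{small}) the total number of parts never exceeds
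\[3^\rho(N+4m2^mn/c)\leq2\cdot3^\rho N.\]
At time $i$, all entries of a part have the same record and the same end block. Hence the sum in the lemma is at most
\[2e^{-0.0002m}2^mN+2(k+1)2^{0.97m}3^\rho N\leq3^\rho2^{(1-\gamma)m}N.\]
Each of the at most $(k+1)8^m$ choices of $(r,\mathcal B,\mathcal E,\mathcal M)$ deletes at most $2m3^maN$ entries. By (\ref{small}), the total is less than $2^{-2m}n$.
\end{proof}

The \emph{triple} of an entry is $(F,\beta,\beta')$, where $F$ is its record, $\beta$ its start block, and $\beta'$ its end block. For real parameters $\theta$ and $\kappa$, give a record the weight
\[\operatorname{wt}(F)=2^{-m-\theta(m/2-\ell(F))-\kappa\rho(F)}.\]

\begin{lemma}\label{kraft}
One can delete at most $n/g$ forward entries so that the set $\mathcal T$ of triples of the remaining forward entries has the following properties. First, $|\mathcal T|\leq n/g$. Second, whenever $|\theta|\leq\gamma/4$ and $2^{-\kappa}\leq\gamma/200$, every start block $\beta$ satisfies
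\[\sum_{F,\beta':\,(F,\beta,\beta')\in\mathcal T}\operatorname{wt}(F)\leq2^{2m\theta^2+3m2^{-\kappa}+2/k}.\]
\end{lemma}

\begin{proof}
Make the deletions of Lemma \ref{few}. For each record $F$, tile the forward entries with that record by the $N_F$ end blocks that contain them. Pull the tiling back through the leg, using (S), (M) or (L) as the letters of $F$ indicate. At time $i$ we have at most $2^{\rho(F)}$ tiled sets, with at most
\[t_F=3^{\rho(F)}(N_F+2m2^mn/c)\leq2\cdot3^mN\]
parts in total, each inside one end block. Over all $F$, this deletes at most $2m9^maN$ entries.

Let $e_F(\beta)$ be the number of these parts whose first entry lies in $\beta$. In any one tiling, all but the first of the parts that meet $\beta$ begin in $\beta$. So at most
\begin{equation}\label{degree}2^{\rho(F)}+e_F(\beta)\end{equation}
triples start with $F$ and $\beta$. In particular, there are at most $3\cdot9^mN\leq n/g$ triples.

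Put $\eta=\gamma/200$ and $e(\beta)=2^{-m}\sum_F\eta^{\rho(F)}e_F(\beta)$. By Lemma \ref{few} and (\ref{small}), the sum of $t_F$ over the records with a given set of $\rho$ letters $M$ is at most $2\cdot9^\rho2^{(1-\gamma)m}N$. Since $1+9\eta\leq2^{\gamma/8}$ and $g^2\leq2^{\gamma m/4}$,
\[\sum_\beta e(\beta)\leq2\,(1+9\eta)^m2^{-\gamma m}N\leq2\cdot2^{-5\gamma m/8}\,\frac N{g^2}.\]
Hence the start blocks with $e(\beta)>2^{-\gamma m/4}$ contain at most $2n/g^3$ entries. We delete their forward entries too. Fewer than $n/g$ entries have been deleted in all.

For any other start block, the second term of (\ref{degree}) contributes at most $2^{|\theta|m/2}e(\beta)\leq2^{-\gamma m/8}\leq1/k$ to the sum in the lemma. The first term contributes
\[\sum_F2^{\rho(F)}\operatorname{wt}(F)=\left(\frac{2^{\theta/2}+2^{-\theta/2}}2+2^{-\theta/2-\kappa}\right)^m\leq(1+\theta^2+2^{1-\kappa})^m.\]
The claim follows from the inequality $1+y\leq e^y$.
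\end{proof}

Call a nonnegative matrix \emph{substochastic} if its row sums are at most 1. Define the \emph{excess} of a record by
\[\Phi(F)=\theta\left(\frac m2-\ell(F)\right)+\kappa\rho(F)+\frac2\gamma\,m\theta^2+3m2^{-\kappa}.\]

\begin{corollary}\label{matrix}
For every real $\theta$ and every $\kappa$ with $2^{-\kappa}\leq\gamma/200$, there is a substochastic matrix $P$, determined by $\mathcal T$, $\theta$ and $\kappa$, such that
\[-\log P(\beta,\beta')\leq m+\Phi(F)+2/k\qquad\text{for all }(F,\beta,\beta')\in\mathcal T.\]
\end{corollary}

\begin{proof}
If $|\theta|\leq\gamma/4$, let $P(\beta,\beta')$ be the total weight of the records $F$ with $(F,\beta,\beta')\in\mathcal T$, divided by the bound in Lemma \ref{kraft}. If $|\theta|>\gamma/4$, then $\theta(m/2-\ell(F))+2m\theta^2/\gamma\geq0$, so the matrix for $\theta=0$ will do.
\end{proof}

The mirror image of Corollary \ref{matrix} applies to backward entries. It leads from blocks of level $s$ of $p^{i+m}$ to blocks of level $s-2$ of $p^i$.

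\section{Extending the connection to all passes}
\subsection{Choosing the levels}
For a given entry, a \emph{stretch} is a maximal sequence of consecutive legs of the same direction. Number the legs of a stretch by $d=1,2,\dots$, starting from its last leg if it is forward, and from its first leg if it is backward. Corollary \ref{matrix} lets us descend two levels per leg for free, so we can use high levels where $d$ is large. We use this freedom to make letters $M$ harmless.

Let $R$ be an absolute constant, chosen below. For $0<u<1$, the \emph{profile} of $u$ is the sequence
\[s_u(d)=W+d+\lceil u(d+R)\rceil,\qquad 0\leq d\leq T.\]
Its increments are 1 or 2. For large $k$, there are at most $k^2$ different profiles, and $W+2\leq s_u(d)\leq k-W$ when $d\geq1$.

Let $u$ be random, with density $30u^2(1-u)^2$. For a given $d\geq1$, write $h=d+R$, and let $w_i$ be the probability that $\lceil uh\rceil=i$. So $w_i=0$ unless $1\leq i\leq h$. In leg number $d$ we use the level $s_u(d)$ and the parameters
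\[\kappa=2\log h,\qquad\theta=\theta_i=\kappa\,\frac{w_{i+2W}-w_i}{w_i},\qquad\text{where }i=\lceil uh\rceil.\]
These depend only on $d$ and the profile. They are chosen so that a summation by parts cancels the cost of the letters $M$, much as in the proof of the van Trees inequality in statistics.

\begin{lemma}\label{average}
Whatever the sizes of an entry in leg number $d$, the expected excess of its record is $O(m(\log h)^2/h^2)$, with an absolute implied constant.
\end{lemma}

\begin{proof}
Fix a pass of the leg. There is an integer $v$, independent of $u$, such that the letter of the entry is $L$ if $i\leq v$, is $M$ if $v<i\leq v+2W$, and is $S$ otherwise. Put $\omega_v=w_{v+1}+\dots+w_{v+2W}$. The expected contribution of this pass to the first two terms of $\Phi$ is
\[\frac12\sum_{i=1}^hw_i\theta_i-\sum_{1\leq i\leq\min(v,h)}w_i\theta_i+\kappa\omega_v.\]
Since $w_i\theta_i=\kappa(\omega_i-\omega_{i-1})$ for $1\leq i\leq h$, and $\omega_v=0$ for $v\geq h$, this equals $\kappa\omega_0/2$ when $v\geq0$. When $v<0$, it equals $\kappa\omega_v-\kappa\omega_0/2\leq\kappa\omega_0/2$. Moreover, $\omega_0=O(h^{-3})$.

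Let $i'=\min(i,h+1-i)$. The density vanishes to second order at both ends, so $w_i=\Omega(i'^2/h^3)$ and $|w_{i+2W}-w_i|=O(i'/h^3)$. Therefore $\sum_iw_i\theta_i^2=O(\kappa^2/h^2)$. The last term of $\Phi$ is $3m/h^2$.
\end{proof}

The series $\sum(\log h)^2/h^2$ converges, and $m=O(\log g)$. So we can fix $R$, with $R^{-2}\leq\gamma/200$, such that the expected total excess in any stretch is at most $\frac14\log g=5\log k$. The stretches of an entry do not depend on $u$, so we obtain the following.

\begin{corollary}\label{profile}
For an entry with $r$ stretches, there is a profile for which the total excess of its records in all legs is at most $5r\log k$.
\end{corollary}

\subsection{The count}

\begin{theorem}\label{count}
There is an absolute constant $C$ such that $\mu_k\leq k^C2^k$ for all $k\geq2$.
\end{theorem}

\begin{proof}
We may assume that $k$ is large. Choose one history for each list counted by $S_k(n)$. Apply Lemma \ref{kraft} and its mirror image to every leg and every level. This gives at most $2k^2$ sets of triples, which determine all matrices of Corollary \ref{matrix}.

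We first combine these matrices. Fix a profile, write $s_0=s_u(0)$, and fix a sequence of consecutive legs, from time $j$ to time $j'$. A block determines the blocks of higher levels that contain it. So, treating the legs as a forward stretch and multiplying their matrices, we get a substochastic matrix that leads from blocks of level $s_0+1$ of $p^j$ to blocks of level $s_0$ of $p^{j'}$.

Treating the legs as a backward stretch, we similarly get a substochastic matrix $Q$ that leads from blocks of level $s_0+1$ of $p^{j'}$ to blocks of level $s_0$ of $p^j$. As $Q$ has $g$ times as many columns as rows, its average column sum is at most $1/g$. Call a block \emph{heavy} if its column sum exceeds $k^8/g=k^{-12}$. Replace the heavy columns by zeros, transpose, and multiply by $k^{12}$. The result is a substochastic matrix that leads forward in time, from level $s_0$ to level $s_0+1$. For each of the at most $k^4$ choices of a profile and a sequence of legs, the heavy blocks contain at most $n/k^8$ entries.

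Next we record the matrices cheaply. For each triple in each of our sets, choose an entry that has this triple, and call it a \emph{witness}. Call an entry \emph{special} if it is a witness, if it was deleted in some application of Lemma \ref{kraft}, or if it lies in a heavy block. There are at most $4k^2n/g+n/k^4\leq n/k^3$ special entries. The \emph{outline} of the history consists of the following data.
\begin{enumerate}
\item The set of special entries. There are at most $2^n$ choices.
\item The history restricted to that set. There are at most $4^{Kn/k^3}$ choices.
\item The block of level $W$ of each special entry at each time. At each time these form a weakly increasing sequence, so there are at most $2^{(K+1)(n/k^3+n/g^W)}$ choices.
\item For each special entry and each set of triples, the record of the triple it witnesses, if any. There are at most $(3^m+1)^{2n/k}$ choices.
\end{enumerate}
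So there are $2^{O(n)}$ outlines, with an absolute implied constant. The outline determines all our matrices, and the final block of each special entry.

Fix an outline, and let $s^*=W+R+1$, which is at least $s_0+1$ for every profile. Choose a profile, and cut the $T$ legs into $r$ stretches of alternating directions. The product of the matrices of these stretches leads from an entry $x$, whose blocks in $p^0$ are known, to the blocks of level $s^*$ of $p^K$. Give this product the coefficient $\frac12k^{-2-r}$. The coefficients of all choices add up to at most 1, so the resulting linear combination $\Pi$ is substochastic.

Let $x$ be an entry that is not special, and let $\beta$ be its block of level $s^*$ in $p^K$. Consider the term of $\Pi$ given by the true stretches of $x$ and the profile of Corollary \ref{profile}. At least $(r-1)/2$ of the stretches are backward, and each of those gains a factor $k^{12}$. By Corollary \ref{matrix},
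\begin{align*}
-\log\Pi(x,\beta)&\leq1+(2+r)\log k+\left(K+5r\log k+\frac{2T}k\right)-6(r-1)\log k\\
&\leq K+8\log k+3.
\end{align*}
As $\Pi$ is substochastic, the outline leaves at most $8k^82^K$ possibilities for $\beta$. Once every entry has its block, there are at most $g^{s^*n}$ ways to order the entries inside the blocks. Therefore
\[S_k(n)\leq2^{O(n)}\left(8k^82^Kg^{s^*}\right)^n.\]
Since $K=k+O(\log k)$ and $g^{s^*}=k^{O(1)}$, the theorem follows.
\end{proof}

We can now answer Knuth's question.

\begin{theorem}
The least number of stacks in series that sort every permutation of length $n$ is
\[f(n)=\log_2n-\Theta(\log\log n).\]
The same estimate holds for the number of stacks needed to sort almost all permutations of length $n$.
\end{theorem}

\begin{proof}
The upper bound is Corollary \ref{upper}. If $k$ stacks, with $2\leq k\leq\log n$, sort at least $n!/2^n$ permutations of length $n$, then Theorem \ref{count} gives $n/(2e)\leq\mu_k\leq k^C2^k$. Hence $k\geq\log n-C\log\log n-O(1)$.
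\end{proof}

The constant in the second term remains to be found, and our value of $C$ is certainly far too large. The construction loses a factor $\log k$ because its rounds do not overlap in time. If a new round could start at every pass, one would expect to sort all permutations of length proportional to $k2^k$. We guess that $\mu_k=\Theta(k2^k)$ and $f(n)=\log n-\log\log n+O(1)$, but we have proved neither bound in this form.

\end{document}
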